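\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\ang}[1]{\left\langle #1\right\rangle}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Reachability Labels for Planar Digraphs\\ under Any Number of Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study reachability in a directed planar graph after some of its vertices and edges have failed. We show that the vertices and edges of every $n$-vertex planar digraph $G$ can be given labels of $\polylog n$ bits with the following property. For any vertices $s,t$ and \emph{any} set $F$ of failed vertices and edges, the labels of $s$, $t$, and the members of $F$ determine whether $s$ reaches $t$ in $G\setminus F$. The label length does not depend on $|F|$, the scheme is deterministic, and a query takes time polynomial in $|F|$ and $\log n$. Labels of this length were previously known for one failure.

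The construction has two parts. The first uses planar duality to reduce any number of failures to one integer-valued function of two vertices and two faces. The second is a labeling scheme for this function. It rests on an exchange lemma that expresses the function through instances in which only two of the four arguments vary.
\end{abstract}

\section{Introduction}

A network whose layout is fixed can still lose nodes and links at any moment. A \emph{$d$-failure oracle} preprocesses the layout so that, given a set $F$ of $d$ failed elements, it can tell which vertices are still joined by a path. Borradaile, Pettie, and Wulff-Nilsen~\cite{BPW12} gave such an oracle for undirected planar graphs. It has linear size and optimal query time, and a single structure serves every value of $d$.

The problem becomes harder in two natural ways. The links may be \emph{directed}, so that there are no components to report and no spanning tree certifies the answers. The oracle may also have to be \emph{distributed}: each vertex and edge receives a short label, and a query must be answered from the labels of the elements it names, with no access to the graph. This paper handles both requirements at once, with no bound on $d$.

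\paragraph{Results.}
We give a deterministic labeling scheme for reachability in planar digraphs under arbitrary sets of vertex and edge failures (Theorem~\ref{thm:main}). The labels have $\polylog n$ bits, independent of $d$, and a query takes $O(d^3+d^2\polylog n)$ time. To our knowledge, polylogarithmic labels were not known even for $d=2$. Storing the labels in an array gives an oracle of size $\tilde O(n)$ with the same query time. The exponent of $\log n$ is a large constant that we have not optimized, and we do not claim near-linear preprocessing time.

\paragraph{Prior Work on Undirected Graphs.}
Failure oracles for general graphs are now close to optimal~\cite{DP20,LS22}. In general graphs, labels for $d$ vertex failures need $\Omega(d)$ bits~\cite{PPP24}, and $\tilde O(d^2)$ bits suffice~\cite{LPS25}. In planar graphs the dependence on $d$ disappears. Courcelle et al.~\cite{CGKT08} gave $O(\log n)$-bit labels for triconnected planar graphs, and Abraham, Chechik, and Gavoille~\cite{ACG12} gave polylogarithmic labels for all planar graphs that also approximate distances. Our theorem shows that independence from $d$ persists when the edges are directed.

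\paragraph{Prior Work on Directed Graphs.}
Without failures, planar digraphs have $O(\log^2 n)$-bit reachability labels, due to Thorup~\cite{Tho04}. Italiano, Karczmarz, and Parotsidis~\cite{IKP21} gave an oracle for one failure with $O(n\log n)$ space and $O(\log n)$ query time. The closest work to ours is that of Chechik, Mozes, and Weimann~\cite{CMW23} and Boneh et al.~\cite{BCGMW25}, who obtained polylogarithmic labels for one failure. We use their scheme as a subroutine. For a constant number of failures, the distance oracle of Charalampopoulos, Mozes, and Tebeka~\cite{CMT19} has $\tilde O(\sqrt n)$ query time at near-linear space. Failures can also be fed to a dynamic algorithm, at a cost of $\tilde O(\sqrt n)$ each~\cite{DS07}. Karczmarz and W{\l}odarczyk~\cite{KW26} recently reduced this to $O(n^{0.49})$ in the offline setting.

Several of our tools have earlier sources. Recognizing $s$-$t$ cuts by counting the crossings of dual cycles with a fixed path is standard in planar flow algorithms; see~\cite{Eri10}. Italiano et al.~\cite{IKLS17} treated deletions in a planar digraph by passing to the dual. The potentials in Lemma~\ref{lem:opt} are those of Khuller, Naor, and Klein~\cite{KNK93}, and Lemma~\ref{lem:orbit} follows the idea of distance labels for interval graphs~\cite{GP08}. The layers and directed separators are Thorup's~\cite{Tho04}.

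\paragraph{Overview.}
Section~\ref{sec:defs} defines the four-argument function $\delta$. Sections~\ref{sec:edge} and~\ref{sec:vertex} reduce edge and vertex failures to evaluating $\delta$. Section~\ref{sec:anchored} proves the exchange lemma, for queries whose arguments lie on given directed paths. Section~\ref{sec:reduction} reduces general queries to these.

\section{Definitions, Notation, and Basic Facts}\label{sec:defs}

The input is a simple planar digraph on $n$ vertices. The graphs derived from it have $O(n)$ edges and may have loops and parallel edges. The words \emph{connected} and \emph{component} ignore directions. A \emph{walk} may traverse edges backwards, while a \emph{directed} walk may not. We write $u\to v$ if there is a directed walk from $u$ to $v$, and $K(u)$ for the strongly connected component of $u$. In an in-forest $\tau$, the directed path from $a$ to its root is $\tau[a]$. A quantity is \emph{small} if it is $(\log n)^{O(1)}$. A \emph{small scheme} is a deterministic labeling scheme whose label length and decoding time are small.

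\begin{Lem}[\cite{Tho04,BCGMW25}]\label{lem:known}
Planar digraphs have small schemes that decide whether $s\to t$, and whether $s\to t$ after the removal of one given vertex.
\end{Lem}

\paragraph{Duality.}
Let $G=(V,E)$ be a connected digraph embedded in the sphere. Its dual $D$ has a vertex for each face of $G$. We regard each $e\in E$ also as an edge of $D$, directed from the face on its left to the face on its right. A \emph{point} is a vertex of $G$ or of $D$.

We identify a walk with the vector in $\mathbb Z^E$ that counts forward minus backward traversals. For a walk $P$ in $D$ and a walk $Q$ in $G$, the inner product $\ang{P,Q}$ is their signed number of crossings. We use the following standard facts.
\begin{itemize}
\item If $P$ and $Q$ are closed, then $\ang{P,Q}=0$.
\item If one of them is a simple cycle, then $\ang{P,Q}\in\{-1,0,1\}$. The value is nonzero iff the cycle separates the ends of the other walk.
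\item If both are directed, then $\ang{P,Q}\ge0$, with equality iff they share no edge. In that case we call them \emph{disjoint}.
\item For any $\pi:V\to\mathbb Z$, the vector with value $\pi(v)-\pi(u)$ on each edge $(u,v)$ of $G$ is a circulation in $D$.
\end{itemize}

\paragraph{Weights and queries.}
Fix a rooted spanning tree $T$ of $G$, and let $T^*$ be the spanning tree of $D$ formed by the other edges. A rooted spanning tree is \emph{shallow} if every root path consists of $O(1)$ directed paths, each pointing toward or away from the root. For vertices $s,t$ of $G$ and $a,b$ of $D$, define the weights
\[
w_{st}(P)=\ang{P,T[s,t]},\qquad w^*_{ab}(Q)=\ang{T^*[a,b],Q},
\]
where $T[s,t]$ is the tree path from $s$ to $t$. Note that $w_{su}+w_{ut}=w_{st}$. If $P$ goes from $a$ to $b$ and $Q$ from $s$ to $t$, then $P-T^*[a,b]$ and $Q-T[s,t]$ are closed, and so
\begin{equation}\label{eq:sum}
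\ang{P,Q}=w_{st}(P)+w^*_{ab}(Q).
\end{equation}
For a \emph{query} $(a,b;s,t)$ let
\[
\delta(a,b;s,t)=\inf_P w_{st}(P),\qquad \delta^*(a,b;s,t)=\inf_Q w^*_{ab}(Q),
\]
where $P$ ranges over directed $a$-$b$ walks and $Q$ over directed $s$-$t$ walks. A walk attaining the infimum is \emph{optimal}. The query is \emph{proper} if $a\to b$ and $s\to t$. By~\eqref{eq:sum}, both values are then finite, and no directed cycle of either graph has negative weight.

This section and Section~\ref{sec:anchored} do not assume that $T$ is shallow, and their statements have two symmetries. The \emph{dual} of a statement exchanges $G,T,w,\delta,s,t$ with $D,T^*,w^*,\delta^*,a,b$. \emph{Reversal} turns around the edges of just one of the two graphs and mirrors the sphere. It exchanges $a$ with $b$, or $s$ with $t$.

\begin{Lem}\label{lem:opt}
(i) Every proper query has a directed $a$-$b$ path and a directed $s$-$t$ path that are disjoint. Hence $\delta^*=-\delta$, and both walks in any disjoint pair are optimal.

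(ii) For fixed $b$ and $t$ there is an in-tree $\tau$ in $D$, rooted at $b$, such that $\tau[a]$ is optimal for $(a,b;s,t)$ whenever $\delta(a,b;s,t)$ is finite.
\end{Lem}
\begin{proof}
Fix $a$ and a directed $a$-$b$ path $P_0$. For (i) let $E_0=\emptyset$, and for (ii) let $E_0$ be the set of edges on no directed $a$-$b$ walk. Call a walk in $G$ \emph{legal} if it traverses only edges of $E_0$ backwards. Give the edges of $P_0$ length 1 and all others length 0. Let $\pi(v)$ be the length of a shortest legal walk from $v$ to $t$, or $|E|+1$ if there is none.

For an edge $e=(u,v)$ of $G$ put $x(e)=P_0(e)+\pi(v)-\pi(u)$. Then $x\ge0$, and $x$ vanishes on $E_0$ and on all shortest legal walks to $t$. Since $x-P_0$ is a circulation in $D$, the support of $x$ contains a directed $a$-$b$ path $P$. Every $s$ with a legal walk to $t$ therefore has one, $Q$, that shares no edge with $P$. Together with~\eqref{eq:sum} this proves (i).

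For (ii), any directed $a$-$b$ walk $P'$ satisfies $w_{st}(P')-w_{st}(P)=\ang{P'-P,Q}\ge0$. So $P$ is optimal for every $s$ with a legal walk to $t$. If $s$ has none, consider the set of vertices it reaches legally. No edge leaves this set, and no edge of $E_0$ enters it. The entering edges form a nonnegative circulation of weight $-1$ in $D$. Thus a negative cycle lies on a directed $a$-$b$ walk, and $\delta=-\infty$.

To build $\tau$, start from $b$ and scan the vertices $a$ that reach $b$, in reverse topological order of their strong components. Add the path $P$ for $a$, up to its first vertex $y$ already in the tree. Every $s$ that gives a finite value for $a$ gives one for $y$, so replacing the rest of $P$ by $\tau[y]$ preserves optimality. The new vertices lie in $K(a)$, so they have finite values for the same vertices $s$ as $a$ does. Their tree paths are optimal because they are suffixes of $\tau[a]$.
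\end{proof}

\begin{Lem}\label{lem:legs}
Fix weights $w_{st}$. Let $S$ be a directed path in $D$, let $X$ be a vertex set that avoids $S$ and contains no negative directed cycle, and let $a\in X$. A \emph{leg} is a directed walk from $a$ to $S$ with all vertices but the last in $X$. There are at most two legs such that every leg can be replaced, with no increase in weight, by one of them followed by a directed subpath of $S$.
\end{Lem}
\begin{proof}
It suffices to consider the legs in a shortest path tree. Define the \emph{excess} of a leg ending at $x$ as its weight minus the weight of $S$ up to $x$. Two tree legs, without their common prefix, form a simple cycle with a subpath of $S$. So their excesses differ by at most 1. Take the tree leg that ends earliest on $S$, and the one that ends earliest among those of minimum excess.
\end{proof}

\begin{Lem}\label{lem:orbit}
For a nondecreasing map $g:[m]\to[m]$ there are $O(\log m)$-bit labels such that $j$ and the labels of $x$ and $y$ determine whether $g^j(x)\le y$.
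\end{Lem}
\begin{proof}
Orbits are monotone, so the arcs from $x$ to $g(x)$ form a forest rooted at the fixed points. Order siblings by value. Label a vertex with its value, its root, its depth, and the preorder interval of its subtree. Let $z=g^j(x)$. The label of $x$ determines the root of $z$, the depth of $z$, and the side of the root on which $z$ lies. Vertices of different trees compare as their roots do. Within a tree, of two vertices on the same side of the root, the deeper one is farther from the root in value. At equal depth, $z\le y$ iff the preorder number of $x$ is at most the last one in the subtree of $y$.
\end{proof}

\begin{Lem}\label{lem:count}
Let $S$ be a directed path in $G$ and $\tau$ an in-forest in $D$. There is a small scheme that, given a vertex $a$ of $D$ and a vertex $v$ of $S$, counts the edges of $\tau[a]$ that lie on $S$ before $v$, and those that lie on $S$ after $v$.
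\end{Lem}
\begin{proof}
For $e\in S\cap\tau$ let $h(e)$ be the next edge of $S$ on the way from $e$ to its root, if there is one. Slitting the sphere along $S$ gives a disc, in which the forest path from $e$ to $h(e)$ runs from the right side of $S$ to the left side. If $e<e'$ and $h(e)>h(e')$, the ends of the two paths interleave on the boundary. The paths then meet and coincide from there on, a contradiction. So $h$ extends to a nondecreasing map on the edges of $S$.

The edges of $\tau[a]\cap S$ form an initial segment of an orbit. The label of $a$ holds their number and the Lemma~\ref{lem:orbit} label of the first one. The label of $v$ holds that of the edge preceding $v$. Binary search gives the counts.
\end{proof}

\paragraph{Protocols.}
We describe some schemes as protocols. Each of $O(1)$ \emph{players} holds a point and has the whole graph. A \emph{referee}, who does not have the graph, runs for a small amount of time and sends the players requests of $O(\log\log n)$ bits. A reply has small length and depends only on the request and the player's point. Labeling each point with its replies to all possible requests turns a protocol into a small scheme.

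A player \emph{knows} an object if the referee can specify it to her within such a request. Suppose the objects she knows determine a small list. She can send identifiers of its entries, and the referee can select one with $O(\log\log n)$ further bits, so she knows that entry too. We will nest such selections only to constant depth. A player can supply the label of any point she knows, in any small scheme determined by objects she knows.

\section{Edge Failures}\label{sec:edge}

In the dual, a failed edge is one that may be traversed backwards.

\begin{Lem}\label{lem:cut}
Let $F\subseteq E$, and call a walk in $D$ \emph{allowed} if it traverses only edges of $F$ backwards. If $s\to t$ in $G\setminus F$, then every allowed closed walk $C$ has $w_{st}(C)\ge0$. Otherwise some allowed simple cycle has weight $-1$.
\end{Lem}
\begin{proof}
If $Q$ is a directed $s$-$t$ path avoiding $F$, then $w_{st}(C)=\ang{C,Q}\ge0$. Otherwise let $\pi$ be the indicator of the set reachable from $s$ in $G\setminus F$. The circulation defined by $\pi$ is negative only on $F$, and its weight is $\pi(t)-\pi(s)=-1$. Decompose it into simple cycles that follow its signs. One of these is negative.
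\end{proof}

Suppose $T$ is shallow. Theorem~\ref{thm:delta} in Section~\ref{sec:reduction} then gives a small scheme for $\delta$ on proper queries, and edge failures can be handled as follows. First check that $s\to t$ in $G$. Form a digraph on the dual endpoints of the failed edges, with an arc $(a,b)$ of weight $\delta(a,b;s,t)$ whenever $a\to b$. Add the reverse of each failed edge. Its weight is determined by ancestry in $T$, and hence by preorder intervals. By Lemma~\ref{lem:cut}, $s\to t$ in $G\setminus F$ iff this digraph has no negative cycle.

\section{Vertex and Edge Failures}\label{sec:vertex}

The label of a vertex has no room to describe all of its edges, so vertex failures need a further step. We subdivide every edge of the input and let the new vertex fail in its place. From now on $F$ is a set of vertices, and we may assume $s,t\notin F$. Components of the input are labeled separately.

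\subsection{Obtaining a shallow tree}\label{sec:layers}

We use Thorup's \emph{layers}~\cite{Tho04}. Let $L_0$ be the set reachable from an arbitrary vertex. For odd $i$, let $L_i$ consist of the remaining vertices that reach $L_{<i}$. For even $i>0$, let it consist of the remaining vertices reachable from $L_{<i}$. Each $L_{\le i}$ is connected, and every directed walk lies in two consecutive layers.

For each $i$, take the subgraph induced by $L_{\le i+1}$ and, if $i>0$, contract $L_{<i}$ to a root. The searches that define the layers give this graph a shallow tree. We treat a contracted root as one more failed vertex, and copy its label to all vertices of its graph. Each vertex occurs uncontracted in at most two of these graphs, and $s$ reaches $t$ after the failures iff it does so in one of them. We may therefore assume that $G$ has a shallow tree $T$.

\subsection{The labeling scheme}

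Replace each vertex $v$ by a cycle, its \emph{ring}, which has one vertex for each incident edge end and bounds a new face $v^\circ$. Identify $v$ with the ring vertex at its parent edge in $T$. The ring of the root gets an extra vertex for this purpose.

An \emph{orientation} $\beta$ makes each ring a directed cycle, so that each $v^\circ$ is a source or a sink of the dual. The resulting graph $G_\beta$ has the same reachability relation as $G$. Using the bits of the vertex names and their complements, choose $O(\log n)$ orientations such that for all $u\ne v$, one of them makes $u^\circ$ a source and $v^\circ$ a sink.

Extend $T$ to a spanning tree $T_\beta$ of $G_\beta$ by adding each ring minus one of its two edges at $v$. Choose the omitted edge so that the ring path points away from $v$ if the parent edge points to $v$, and toward $v$ otherwise. Then $T_\beta$ is shallow.

We need a common weight for all orientations. Fix one of them, called $0$. All the $G_\beta$ share one drawing, and the crossing number of two walks does not depend on edge directions. As curves, $T_\beta[s,t]$ and $T_0[s,t]$ differ by
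\[
c_{\beta,v}=\epsilon_{\beta,v}\bigl([v\text{ is a proper ancestor of }t]-[v\text{ is a proper ancestor of }s]\bigr)
\]
clockwise turns around the ring of each $v$. Here ancestry is in $T$, and $\epsilon_{\beta,v}\in\{-1,0,1\}$ depends only on the omitted edges.

Define a \emph{segment} to be a dual walk that leaves some $u^\circ$, traverses original edges forwards, and enters some $v^\circ$ with $v\neq u$. It crosses two rings, once each. So its weights with respect to $T_\beta$ and $T_0$ differ by an amount determined by $c_{\beta,u}$ and $c_{\beta,v}$. If $\beta$ makes $u^\circ$ a source and $v^\circ$ a sink, then the segments from $u^\circ$ to $v^\circ$ are exactly the directed walks between them.

\paragraph{\texttt{label}$(v)$:}
Store the name of $v$, its preorder interval in $T$, and its labels from Lemma~\ref{lem:known}. For each $\beta$, store $\epsilon_{\beta,v}$, the reachability label of $v^\circ$ in the dual of $G_\beta$, and the labels of $v$ and $v^\circ$ from Theorem~\ref{thm:delta} for $(G_\beta,T_\beta)$.

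\paragraph{\texttt{reachable?}$(s,t,F)$:}
Answer \emph{no} if $s$ does not reach $t$ in $G$, or in $G\setminus\{v\}$ for some $v\in F$. Otherwise build a digraph $H_F$ on $F$. It has an arc $(u,v)$ if there is a segment from $u^\circ$ to $v^\circ$, weighted by the least $T_0$-weight of such a segment. This weight comes from the proper query $(u^\circ,v^\circ;s,t)$ in a suitable $G_\beta$. Answer \emph{no} iff $H_F$ has a negative cycle.

\begin{Lem}
The answer is correct.
\end{Lem}
\begin{proof}
Failing $F$ in $G$ is equivalent to failing the ring edges of $F$ in $G_0$. We apply Lemma~\ref{lem:cut} to those edges. A negative cycle of $H_F$ gives a negative allowed closed walk, so every answer \emph{no} is correct.

Conversely, suppose $s$ does not reach $t$ in $G\setminus F$, and let $C$ be a negative allowed simple cycle. For $v\notin F$, the cycle cannot visit $v^\circ$, which is a source or a sink. If $C$ visits at most one ring face, it is also allowed for a set of at most one failed vertex, and the first test answers \emph{no}. Otherwise $C$ is a concatenation of segments, and $H_F$ has a negative cycle.
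\end{proof}

Running the Bellman--Ford algorithm on $H_F$ gives our main result.

\begin{theorem}\label{thm:main}
The vertices and edges of every $n$-vertex planar digraph $G$ can be given labels of $(\log n)^{O(1)}$ bits with the following property. For all vertices $s,t$ and every set $F$ of $d\ge1$ vertices and edges, a deterministic algorithm decides whether $s$ reaches $t$ in $G\setminus F$ from the labels of $s$, $t$, and the members of $F$, in $O(d^3)+d^2(\log n)^{O(1)}$ time.
\end{theorem}

A query may also insert new edges, even ones that violate planarity. Given the labels of their endpoints, compute reachability in $G\setminus F$ among $s$, $t$, and these endpoints, add the new edges, and search the resulting graph.

\section{Anchored Queries}\label{sec:anchored}

An \emph{anchored query} is a proper query $(a,b;s,t)$ together with a directed path $S_z$ through each $z\in\{a,b,s,t\}$, in the graph containing $z$. We call these four points the \emph{originals}. The \emph{anchor} $\hat z$ is the first vertex of $S_z$ if $z\in\{a,s\}$ and the last vertex if $z\in\{b,t\}$. Let $U_z$ be the part of $S_z$ between $z$ and $\hat z$.

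Our aim is to replace originals by their anchors. Take disjoint directed paths $P$ from $a$ to $b$ and $Q$ from $s$ to $t$. If $Q$ also avoids $U_a$, then $U_aP$ is optimal and $a$ can be replaced by $\hat a$. Otherwise we try to cut $Q$ where it meets $U_a$. This works provided that they meet outside $K(a)$.

\subsection{Active points and companions}

No edge lies on a directed cycle in both $G$ and $D$, since the two cycles would have a positive inner product. Similarly, suppose a directed walk in $D$ uses an edge of $K(s)$. It then has a positive inner product with a cycle of $K(s)$, so its ends lie in different faces of $K(s)$.

Call $s$ \emph{active} in a proper query if $a$ and $b$ lie in different faces of $K(s)$. If $s$ is active then every directed $a$-$b$ walk uses an edge of $K(s)$, and otherwise none does. Activity of $t$, $a$, and $b$ is defined symmetrically.

Suppose $U_b$ is not contained in $K(b)$. Delete from $D$ all vertices that reach $b$, and let $B$ be the component of $\hat b$ in what remains. Both $B$ and its complement are connected, and all edges between them point into $B$. These edges therefore form a simple directed cycle $Z_b$ in $G$. Call the side containing $B$ the \emph{inside}, and say that $b$ \emph{covers} the vertices of $G$ inside or on $Z_b$. Directed walks ending at $b$ stay outside $Z_b$, which gives the following property.
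\begin{quote}
(C) If $b$ covers $u$ and $v$, then $w_{uv}$ has the same value on all directed walks from any given vertex to $b$.
\end{quote}
The edge by which $U_b$ leaves $K(b)$ is on $Z_b$, and the later edges of $U_b$ are inside $Z_b$. The \emph{companion} $b'$ is the tail in $G$ of this leaving edge. It lies on $Z_b$ and is incident with a vertex of $K(b)$. If $U_b\subseteq K(b)$, then $b$ has no companion. We define $a'$, $s'$, and $t'$ symmetrically. Originals, anchors, and companions are treated as distinct symbols, even if some of them denote the same point.

\subsection{The exchange lemma}

Let $I$ be a set of inactive points among $a,b$. A \emph{route} is a sequence consisting of $s$, then at most two distinct companions of points in $I$, then $t$. For consecutive terms $u,v$ of a route, define $\lambda(u,v)$ from the expression $\delta(a,b;u,v)$ as follows: for each $z\in I$ whose companion is not one of $u,v$, replace $z$ by $\hat z$ and subtract $w_{uv}(U_z)$. For example, if $I=\{a,b\}$ then
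\[
\lambda(s,a')=\delta(a,\hat b;s,a')-w_{sa'}(U_b).
\]
The \emph{value} of a route is the sum of $\lambda$ over its consecutive pairs. A route is \emph{proper} if each term reaches the next in $G$. Finally, the query is \emph{buried} if some simple directed cycle of $D$ that lies on no directed $a$-$b$ walk has $a$ on one side and both $s$ and $t$ on the other.

\begin{Lem}\label{lem:split}
Every route has value at most $\delta(a,b;s,t)$, and some route attains this value. If the query is not buried, that route is proper. If $s$ or $t$ is active, the query is not buried.
\end{Lem}
\begin{proof}
Extending $a$-$b$ walks along the paths $U_z$ shows that $\lambda(u,v)\le\delta(a,b;u,v)$. The weights $w_{uv}$ along a route sum to $w_{st}$, which proves the upper bound.

Let $P$ and $Q$ be disjoint paths from Lemma~\ref{lem:opt}. Mark an edge of $Q$ with $z\in I$ if it lies on $U_z$. Since $z$ is inactive, such an edge is outside $K(z)$. Thus $z$ has a companion and covers both ends of the edge. If nothing is marked, then $P$ extended along $U_z$ for all $z\in I$ is disjoint from $Q$. It is therefore optimal, and the route $s,t$ has value $w_{st}(P)$.

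Otherwise let $y$ and $z$ be the marks on the first and last marked edges. Take the route $s,y',z',t$, omitting the repetition if $y=z$. We claim that $\lambda(u,v)=w_{uv}(P)$ for each consecutive pair. Let $x$ be the tail of the first marked edge, and let $P^+$ be $P$ extended to the anchors that appear in $\lambda(s,y')$. The part of $Q$ from $s$ to $x$ is disjoint from $P^+$, so $P^+$ is optimal for $w_{sx}$. The walk $P^+$ still has $y$ as an end, and $y$ covers $x$ and $y'$. By (C), $P^+$ is optimal for $w_{sy'}$ as well. This proves the claim for $(s,y')$, and the pair $(z',t)$ is symmetric. For $(y',z')$, use the part of $Q$ from the first marked edge to the last, and apply (C) at both ends. Summing over the pairs, the route has value $w_{st}(P)=\delta(a,b;s,t)$.

Suppose $u\not\to v$ for a consecutive pair of this route. By Lemma~\ref{lem:cut} there is a simple directed cycle $C$ with $w_{uv}(C)=-1$. Since $\delta(a,b;u,v)\ge\lambda(u,v)>-\infty$, the cycle $C$ shares no vertex with any directed $a$-$b$ walk. Hence $K(a)$, $K(b)$, and their companions lie on one side of $C$, which we call the near side. Now $C$ separates $u$ from $v$, and directed walks of $G$ cross it only from the side of $v$ to the side of $u$. If $u$ is on the far side, then $u=s$, and $t$ is on the far side too because $s\to t$. The case where $v$ is on the far side is symmetric. In both cases the query is buried.

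Finally, let $s$ be active, and let $C$ be a simple directed cycle on no directed $a$-$b$ walk. Then $K(s)$ shares an edge with $P$ and none with $C$. So $s$ is on the same side of $C$ as $a$. The same argument applies to $t$.
\end{proof}

We call the following quantities \emph{elementary}. Section~\ref{sec:reduction} shows how the referee obtains them.
\begin{enumerate}
\item[(E1)] Whether one point reaches another, and whether a point is active in a query.
\item[(E2)] The weights $w_{uv}(U_a)$, $w_{uv}(U_b)$, $w^*_{xy}(U_s)$, and $w^*_{xy}(U_t)$, for given $u,v,x,y$.
\item[(E3)] Given $u,v$ and vertices $x\to y$ of $D$, the weight $w_{uv}$ of \emph{some} directed $x$-$y$ walk.
\end{enumerate}
A proper query is \emph{simple} if two of its entries are originals, in their original positions, and each other entry is an anchor or the companion of one of those two originals. A simple query is \emph{exceptional} if it contains a companion in $G$ and a companion in $D$.

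\begin{Lem}[Exchange]\label{lem:exchange}
The value of an anchored query can be computed from $O(1)$ elementary quantities and the values of $O(1)$ simple queries. Up to reversal, the only exceptional query used is $(t',b;b',t)$, and it is used only when $t$ is outside $Z_b$.
\end{Lem}
\begin{proof}
\emph{Case 1: $a$ and $b$ are inactive, and $s$ or $t$ is active.} Apply Lemma~\ref{lem:split} with $I=\{a,b\}$ and maximize over the proper routes. The queries involved are
\[
(\hat a,\hat b;s,t),\ \ (a,\hat b;s,a'),\ \ (a,\hat b;a',t),\ \ (\hat a,b;s,b'),\ \ (\hat a,b;b',t),\ \ (a,b;a',b'),\ \ (a,b;b',a').
\]
Those that occur in proper routes are simple.

\emph{Case 2: $s$ and $t$ are inactive.} Apply the dual of Lemma~\ref{lem:split} with $I=\{s,t\}$. Let $P_0$ be the $a$-$b$ walk from (E3). The values of the proper routes and the number $-w_{st}(P_0)$ are lower bounds on $\delta^*=-\delta$. One of the routes is tight unless the query is buried in the dual sense. In that event a directed cycle of $G$ has all directed $s$-$t$ walks strictly on one side, and $a$ and $b$ on the other. The walk $P_0$ cannot cross this cycle. So it is disjoint from the $s$-$t$ walks, and hence optimal. Thus $\delta^*$ is the largest of the lower bounds.

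\emph{Case 3: otherwise.} By reversal we may assume that $a$ and $s$ are active. Let $\Phi$ be the face of $K(s)$ that contains $a$, and hence all of $K(a)$. A directed $s$-$t$ path $Q$ begins in $K(s)$, and after leaving $K(s)$ it stays in one face of $K(s)$. This face is $\Phi$, because $Q$ uses an edge of $K(a)$. In particular $t\in\Phi$. No directed walk from $b$ visits $\Phi$, since otherwise a directed walk from $a$ would use an edge of $K(s)$ and return to $\Phi$. It follows that $b$ is inactive, and that $Q$ can meet $U_b$ only in edges of $K(s)$.

Apply Lemma~\ref{lem:split} with $I=\{b\}$. Its proof chooses the route through $b'$ only if $Q$ meets $U_b$. In that event $K(s)$ has an edge inside or on $Z_b$. It also has an edge on a directed $a$-$b$ walk, which is outside $Z_b$. So $K(s)$ meets $Z_b$ and therefore contains it. The value of the query is thus determined by (E2), by $(a,\hat b;s,t)$, and, if $b'\in K(s)$, by $(a,b;b',t)$ and $(a,b;s,b')$. All of these queries are proper.

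The query $(a,b;s,b')$ falls under Case 1, since directed $s$-$b'$ walks stay in $K(s)$. When applying that case we treat the last entry as the symbol $b'$, so that $b$ is kept in the last term of each route. This can only increase the term, and the term remains at most $\delta(a,b;u,b')$, where $u$ is the previous entry of the route. So Lemma~\ref{lem:split} still holds. A term $\lambda(b',b')$ is zero, and all other terms are simple.

Write each of the two remaining queries as $(a,y;u,t)$, where $(y,u)$ is $(\hat b,s)$ or $(b,b')$. Here $u\in K(s)$ and $y\notin\Phi$, so $u$ is active. The point $a$ is active too, since $u$ and $s$ lie in the same face of $K(a)$. The dual of the argument in the first two paragraphs of this case reduces $(a,y;u,t)$ to $(a,y;u,\hat t)$ and, if $t'\in K(a)$, to $(t',y;u,t)$ and $(a,t';u,t)$. The first two are simple. The only exceptional one is $(t',b;b',t)$. When it arises we have $Z_b\subseteq K(s)$ and $a,t\in\Phi$, so $t$ is outside $Z_b$, as $a$ is.

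It remains to treat $(a,t';u,t)$. Directed $a$-$t'$ walks stay in $K(a)$ and so avoid the edges of $K(s)$. Hence $w_{su}$ has the same value on all of them, and (E3) provides this value. It is the difference between $\delta(a,t';s,t)$ and $\delta(a,t';u,t)$. Finally, $(a,t';s,t)$ is handled by the dual of the treatment of $(a,b;s,b')$.
\end{proof}

\subsection{Simple queries with two players}

\begin{Lem}\label{lem:two}
Suppose each original is known to one of two players, and both players know all four paths $S_z$. Given access to the elementary quantities, the referee can evaluate every simple query used in Lemma~\ref{lem:exchange}.
\end{Lem}
\begin{proof}
Call a point \emph{public} if both players know it. The anchors are public. We first replace the companions by public points.

\emph{The exceptional query.} Consider $(t',b;b',t)$. Let $p$ be a public vertex of $G$ incident with $\hat b$. It is covered by $b$. For a vertex $v$ of $G$, let $R(v)$ be the set of vertices that reach $v$. Put $\rho(v)=p$ if $p\in R(v)$. Otherwise let $\rho(v)$ be the vertex of $R(v)$ with the least name that is adjacent to the component of $p$ in $G\setminus R(v)$.

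Since $t$ is outside $Z_b$ and $b'\to t$, the sets $R(t)$ and $R(b')$ both contain $Z_b$, and they agree inside it. So $\rho(t)=\rho(b')$. This vertex $\rho$ is public, is covered by $b$, and reaches $t$. By (C), replacing $b'$ by $\rho$ changes the value of the query by a quantity given by (E3). The new query is proper and has only one companion.

\emph{The remaining companions.} These now lie in a single graph, and by duality we may take it to be $G$. Replace $a'$, if it occurs, by a public vertex $p$ of $G$ incident with $\hat a$. Since $a$ covers $p$, property (C) shows that $\delta$ changes by $\pm w_{a'p}(P)$, where $P$ is any directed walk between the first two entries. The walk $P$ starts at $a$. Its other end is public, or becomes public when $P$ is extended along $U_b$. So the player who knows $a$ can report this number, up to a correction from (E2). Replace $b'$ in the same way.

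The query now has two originals and two public entries. It may no longer be proper, but its value is finite. Up to duality and reversal there are two cases.

\emph{The originals are $a$ and $s$.} We need $\delta(a,y;s,v)$ with $y$ and $v$ public. Both players know the tree $\tau$ of Lemma~\ref{lem:opt}(ii) for $y$ and $v$. Applying~\eqref{eq:sum} to $\tau[a]$ and $U_s$ gives
\[
\delta(a,y;s,v)=w_{sv}(\tau[a])=w_{\hat sv}(\tau[a])-\ang{\tau[a],U_s}+w^*_{ay}(U_s).
\]
The player who knows $a$ reports the first term. Lemma~\ref{lem:count}, for $\tau$ and $S_s$, gives the second. The third is elementary.

\emph{The originals are $a$ and $b$.} We need $\delta(a,b;u,v)$ with $u$ and $v$ public, so both players know the weights. Let $S=S_a$. If $b\notin S$, apply Lemma~\ref{lem:legs} in reverse to $b$, taking for $X$ the vertices $x\notin S$ with $\delta(x,b;u,v)$ finite. Some optimal walk ends with one of the resulting legs, whose first vertices and weights the player holding $b$ knows. So it suffices to compute $\delta(a,y;u,v)$ for a vertex $y\in S$ that reaches $b$. This value is not $-\infty$.

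Number the vertices of $S$ as $1,\dots,m$, and let $\pi(x)$ be the weight of $S$ up to $x$. Define the \emph{cost} of a walk from $x\in S$ to $y\in S$ as its weight minus $\pi(y)-\pi(x)$. Let $f(x,y)$ be the infimum of the costs of directed $x$-$y$ walks. Moving forward along $S$ costs nothing, so $f$ is nondecreasing in $x$ and nonincreasing in $y$. Let $g_j(x)$ be the least $y$ with $f(x,y)\le j$, or $m+1$ if there is none, and put $g_j(m+1)=m+1$. Each $g_j$ is nondecreasing. We claim that for $\sigma\in\{-1,1\}$, $j\ge1$, and $f(x,y)>-\infty$,
\[
f(x,y)\le\sigma j\quad\Longleftrightarrow\quad (g_\sigma)^j(x)\le y .
\]
The implication from right to left follows by concatenating walks. For the converse, take an optimal simple path. Its part between two consecutive visits to $S$ is an edge of $S$ or forms a simple cycle with a subpath of $S$. That part therefore costs $-1$, $0$, or $1$. Hence the path can be cut at vertices of $S$ into $j$ pieces, possibly empty, each of cost at most $\sigma$. Monotonicity of $g_\sigma$ gives the claim.

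The referee now finds $f(a,y)$ by binary search over a range of size $O(n)$, using $g_0(a)$ and the labels of Lemma~\ref{lem:orbit} for $g_1$ and $g_{-1}$.
\end{proof}

\section{Reduction to Anchored Queries}\label{sec:reduction}

We now prove the theorem used in Sections~\ref{sec:edge} and~\ref{sec:vertex}.

\begin{theorem}\label{thm:delta}
If $T$ is shallow, there is a small scheme that computes $\delta(a,b;s,t)$ from the labels of $a$, $b$, $s$, and $t$, for every proper query.
\end{theorem}

We move each point of a query onto a directed path that two players know. The exchange lemma then lets us dismiss one player at a time.

\subsection{Regions and fences}

Let $H$ be a connected plane digraph with a shallow tree. Add auxiliary edges until every face has at most three sides, and call the resulting faces \emph{triangles}. The non-tree edges form a tree on the triangles, the \emph{cotree}, of maximum degree 3. Split the cotree recursively, each time deleting an edge that leaves at most $3/4$ of the triangles on either side. The subtrees that arise are the \emph{regions}. Give each single-triangle region one child, an empty region. The hierarchy has depth $O(\log n)$.

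At a region that is split at $e$, mark the root paths of the two ends of $e$ in $H$. At a single triangle, mark the root paths of its corners. The \emph{fences} of a region $Y$ are the maximal directed pieces of the paths marked at its proper ancestors, where a one-vertex path counts as a piece. There are $O(\log n)$ of them. Let $V(Y)$ be the set of corners of triangles of $Y$ that lie on no fence of $Y$. The \emph{frame} of $Y$ consists of the tree edges and the edges of $H$ incident with $V(Y)$.

The region $Y$ is cut out by fundamental cycles whose vertices lie on its fences. So all triangles at a vertex of $V(Y)$ belong to $Y$. This has two consequences.
\begin{enumerate}
\item[(R1)] A walk that leaves $V(Y)$ steps onto a fence of $Y$. No corner of $Y$ lies in $V(Y')$ for another region $Y'$ of the same depth.
\item[(R2)] Removing $Y$ splits the cotree into $O(\log n)$ \emph{classes}. Two triangles of one class are joined by a cotree path that avoids the frame. Hence the crossing number of a closed walk in the frame with a dual walk is unchanged when an end of the dual walk moves within its class.
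\end{enumerate}
The class of a triangle is determined by its preorder number in the cotree and the $O(\log n)$ preorder intervals that describe the edges leaving $Y$.

Assign to each face of $H$ a triangle in it, and to each vertex an incident triangle. The \emph{chain} of a vertex or face consists of the regions containing its triangle, followed by the empty child of the last one. The \emph{private region} of a vertex $z$, with respect to some other points, is the first region $Y$ on its chain that contains none of their triangles. The referee can find it by comparing chains. Either $z\in V(Y)$ or $z$ is on a fence of $Y$. If $Y$ has any fences, then its parent is on the chain of one of the other points. \emph{The player who knows that point therefore knows every fence of $Y$.}

For $G$ we use this construction with the tree $T$. The dual $D$ need not have a shallow tree, so we divide it into layers $L_0,L_1,\dots$ as in Section~\ref{sec:layers}. For each $i$ and each component $O$ of $D[L_{\ge i}]$, call $O\cap(L_i\cup L_{i+1}\cup L_{i+2})$ a \emph{slab}. If $a\in L_j$, then \emph{the slab of $a$} is the one with $i=\max\{0,j-1\}$ that contains $a$. It contains all directed walks that start or end at $a$.

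The complement of $O$ is connected or empty. Contract a spanning tree of it to form a root, and contract a spanning tree of each component of $O\cap L_{\ge i+3}$. The resulting graph $H$ has the same faces as $D$. It has a shallow tree in which every contracted vertex is the root or a leaf. Build regions for $H$, and omit the contracted vertices from the fences and from the sets $V(Y)$. Property (R1) then holds for walks within the slab.

A player cannot know all slabs, so we limit the ones that concern her. The \emph{home} of a vertex of $D$ is itself, and the home of a vertex of $G$ is a fixed incident vertex of $D$. Let $O^+$ be a fixed largest component of $O\cap L_{\ge i+3}$, or the empty set if there is none. A point \emph{sees} the slab if its home is in $O\setminus O^+$. A point sees $O(\log n)$ slabs. Indeed, its home lies in at most three slabs, and for every other slab it sees, the component containing its home shrinks by half from index $i$ to index $i+3$.

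The vertices of $G$ that do not see the slab form two additional classes: those with home in $O^+$, and those with home outside $O$. These two sets of homes are each connected and avoid the slab. So the conclusion of (R2) holds for the additional classes and all closed walks within the slab. The sets $O$ form a laminar family, so membership in these classes can be tested with intervals. When choosing a private region in a slab, we ignore the points that do not see it. The statement above about knowing the fences then remains true.

\subsection{Elementary quantities}

\begin{Lem}\label{lem:forest}
For any in-forest or out-forest in $D$, there is a small scheme that computes $w_{uv}(P)$ for a directed path $P$ of the forest, from the labels of $u$, $v$, and the ends of $P$.
\end{Lem}
\begin{proof}
By reversal and subtraction it suffices to compute $w_{ru}(\tau[a])$, where $\tau$ is an in-forest and $r$ is the root of $T$. One player knows $u$, and another knows both ends of $\tau[a]$. Let $Y$ be the private region of $u$ in $G$ with respect to those ends. Both players know its fences.

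Since $\tau$ is a forest, $G$ remains connected when the edges of $\tau$ are removed. So there is a walk $L$ from $u$ that avoids these edges and stops at its first fence vertex $x$. Then
\[
w_{ru}(\tau[a])=\ang{\tau[a],T[r,x]}+\ang{\tau[a],T[x,u]+L}.
\]
The path $T[r,x]$ consists of $O(1)$ prefixes or suffixes of fences, each traversed forwards or backwards. Lemma~\ref{lem:count} therefore gives the first term. The walk $T[x,u]+L$ is closed and lies in the frame of $Y$. By (R2), the second term depends only on the classes of the ends of $\tau[a]$. The referee sends these classes to the player who knows $u$, and she reports the term.
\end{proof}

We apply this lemma to a fixed list of $O(\log^2n)$ forests. Let $Y$ be a nonempty region of a slab, and let $S$ be a fence of its children. (These include the fences of $Y$.) Scan $S$ from its start. From each vertex not yet visited, search backwards through the unvisited vertices of $V(Y)$. This gives an in-forest that takes each $a\in V(Y)$ to the first vertex of $S$ it can reach through $V(Y)$, if there is one. Build an out-forest symmetrically.

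Slabs with the same value of $i\bmod3$ are disjoint. By (R1), we can therefore merge all forests that have the same value of $i\bmod 3$, depth, fence number, and direction. For each value of $i\bmod3$ we add two more forests: the tree edges within slabs that point toward the root, and those that point away from it. Call a directed walk \emph{tame} if it consists of at most three paths from these forests. The referee can compute its weight when each end of those paths is known to some player.

\begin{Lem}\label{lem:tame}
Let $P$ be a directed walk in a slab that lies in $V(Y)\neq\emptyset$, except possibly for one end on a fence of $Y$. There is a tame walk with the same ends, within the slab and in the frame of $Y$. Moreover, the referee can compute (E1) and (E3) for points known to the players.
\end{Lem}
\begin{proof}
If $P$ ends on a fence $S$ of $Y$, follow the in-forest for $(Y,S)$ and then follow $S$. The case where $P$ starts on a fence is symmetric.

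Otherwise let $Y'$ be the deepest descendant of $Y$, possibly $Y$ itself, such that $P$ lies in $V(Y')$. By (R1), $P$ meets a fence $S$ of the children of $Y'$. The in-forest for $(Y',S)$ takes the start of $P$ to a vertex of $S$ no later than the meeting point. The out-forest reaches the end of $P$ from a vertex of $S$ no earlier than the meeting point. Join these two paths along $S$.

For (E3), apply this to the root region of the slab of $x$. Both $x$ and $y$ see this slab and have $Y'$ on their chains. So the referee can try all pairs $(Y',S)$ until he finds a tame $x$-$y$ walk.

For (E1), reachability is given by Lemma~\ref{lem:known}. To test activity, add to $G$ a vertex in each face, joined to the vertices of that face. Contract each strong component of $G$, and make all edges two-way. The result is planar. Every edge of $G$ outside $K(s)$ has an end outside $K(s)$. Hence $a$ and $b$ lie in the same face of $K(s)$ iff they remain connected in the new graph when the vertex $K(s)$ is removed. Lemma~\ref{lem:known} decides this. The dual test is the same.
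\end{proof}

In what follows, every path $S_z$ is a fence. Fences of $D$ are tame, and fences of $G$ lie in $T$ and so have $w^*$-weight zero. Thus the referee can compute (E2) as well.

\subsection{Anchoring a query}

A \emph{$k$-query} is a proper query in which each point is assigned to a player who knows it, called its \emph{owner}, and there are at most $k$ owners.

\begin{Lem}\label{lem:anchor}
The referee can reduce a $k$-query to a small number of anchored $k$-queries with the same owners, in which each $S_z$ is a fence known to the owner of $z$ and to a second owner.
\end{Lem}
\begin{proof}
We treat the four points in turn, beginning with $a$. Call the points assigned to other players \emph{foreign}. In the slab of $a$, let $Y$ be the private region of $a$ with respect to the foreign points. Every fence of $Y$ is known to a second owner. If $a$ lies on a fence, take that fence as $S_a$. So suppose $a\in V(Y)$.

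The referee tells the owner of $a$ the classes of those of $s,t$ that are foreign, and she substitutes fixed representatives of these classes. By (R2), her weights agree with $w_{st}$ on all closed walks that lie within the slab and in the frame. In particular, she can compute the difference in weight between any two such walks with the same ends. For each fence $S$ she selects the legs of Lemma~\ref{lem:legs}, with $X=V(Y)$. The referee obtains the true weight of a selected leg as the weight of a tame walk with the same ends (Lemma~\ref{lem:tame}) plus the difference she reports.

Suppose an optimal $a$-$b$ walk leaves $V(Y)$. Then it begins with a leg to some fence, so some optimal walk begins with a selected leg $L$. If $L$ ends at $p$, the value of the query is $w_{st}(L)+\delta(p,b;s,t)$. Suppose instead that an optimal walk stays in $V(Y)$. Then $b$ is not foreign, since a foreign $b$ sees the slab and has its triangle outside $Y$. The owner can therefore find a lightest $a$-$b$ walk in $V(Y)$, and the referee obtains its weight as for a leg.

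Thus $\delta(a,b;s,t)$ is the minimum of this last weight, if it exists, and the $O(\log n)$ numbers $w_{st}(L)+\delta(p,b;s,t)$ with $p\to b$. In each new query, $p$ is known to the owner of $a$ and lies on a fence of $Y$.

The point $b$ is treated symmetrically. For $s$ and $t$ we use $\delta^*=-\delta$ and the regions of $G$. No tame walks are needed there. Closing a walk in the frame by a path of $T$ does not change its $w^*$-weight, so by (R2) the owner can compute that weight from the classes alone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
We show by induction on $k\in\{2,3,4\}$ that the referee can evaluate $k$-queries. Apply Lemma~\ref{lem:anchor} and then Lemma~\ref{lem:exchange}. This leaves a small number of elementary quantities, which the referee can compute, and a small number of simple queries. If $k=2$, both owners know all four paths, and Lemma~\ref{lem:two} evaluates the simple queries.

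Suppose $k\ge3$ and there are exactly $k$ owners. A simple query contains two originals, so some owner owns neither of them. Dismiss her. The two originals and their companions are known to the remaining owners. Each anchor was known to two owners, so it is still known to one. The simple query is therefore a $(k-1)$-query.

The input is a $4$-query with one player for each point. The recursion has three levels, and each makes a small number of calls. Along any branch of the recursion, a player is told only $O(1)$ selections from small lists: slabs, regions, classes, fences, legs, and the positions of the points she owns. So every request has $O(\log\log n)$ bits, and the replies and the running time are small. Tabulating the replies gives the labels.
\end{proof}

\end{document}
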